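# A large-scale Hilbert–Smith theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be the fundamental group of a closed aspherical manifold. Suppose that Γ is CAT(0) or coarsely embeds in Hilbert space. We prove that every compactly generated locally compact group quasi-isometric to Γ is a Lie group modulo a compact normal subgroup. In particular, Γ is graphically discrete. We also prove that a commensurated subgroup of type $FP_\infty$ in a Poincaré duality group is commensurable with a normal subgroup, provided its coset space has finite asymptotic dimension.

## 1. Introduction

A locally compact group is *compact-by-Lie* if it has a compact normal subgroup whose quotient is a Lie group, possibly discrete. The large-scale form of the Hilbert–Smith problem asks:

> Is every compactly generated locally compact group quasi-isometric to a Poincaré duality (PD) group compact-by-Lie?

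A positive answer implies that the PD group is *graphically discrete* [MSSW]: whenever it acts geometrically on a connected locally finite graph, the automorphism group of that graph is compact-by-discrete. This rules out the uniform totally disconnected case of the lattice envelope problem of Bader, Furman and Sauer [BFS].

### Previous results

Graphical discreteness is known for the following aspherical manifold groups (see [MSSW, §1.2]):

- nilpotent groups (Trofimov) and certain solvable groups (Dymarz);
- irreducible uniform lattices in semisimple Lie groups (Furman; [BFS]);
- closed aspherical 3-manifold groups [MSSW];
- groups of closed $n$-manifolds, $n\ge5$, with curvature in $[-(1+\frac1{n-1})^2,-1]$ [BFS].

The last statement was conjectured for all negatively curved manifolds in [BFS]. In [MSSW], graphical discreteness was proved for hyperbolic groups with boundary $S^n$, $n\le 3$, and conjectured for all $n$. These cases now follow by applying the Hilbert–Smith theorem announced in [O] to the boundary sphere.

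That argument needs a manifold on which the locally compact group acts, and in general none is available. Quasi-isometries of CAT(0) spaces need not act on the visual boundary, and the boundary of a hyperbolic PD group need not be a manifold.

For commensurated subgroups, Margolis [M] proved that a commensurated $VFP$ subgroup of a virtual PD group is again a virtual PD group. He showed that it is commensurable with a normal subgroup in codimension one (see also [K]) and in 3-manifold groups.

### New results

**Theorem A.** *Let Γ be one of the following:*

1. *the fundamental group of a closed aspherical topological manifold, where Γ coarsely embeds in Hilbert space;*
2. *a PD group quasi-isometric to a proper CAT(0) space;*
3. *a PD group of finite asymptotic dimension.*

*Then every compactly generated locally compact group quasi-isometric to Γ is compact-by-Lie. In particular, every finitely generated group quasi-isometric to Γ is graphically discrete.*

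This settles the problem for all closed nonpositively curved manifolds, and for all closed aspherical manifolds with linear, amenable or hyperbolic fundamental group.

**Theorem B.** *Let H be a commensurated subgroup of type $FP_\infty$ in a virtual PD group Γ. If the coset space Γ/H has finite asymptotic dimension, then H is commensurable with a normal subgroup of Γ. The hypothesis on Γ/H holds if Γ has finite asymptotic dimension and H is non-elementary hyperbolic.*

There is no restriction on the codimension. I do not know how to remove the geometric hypotheses from either theorem, so the question above is not settled here for arbitrary PD groups.

Both theorems follow from a statement about compact groups. A *space* will mean a metric space $X$ such that, for each $r$, the $r$-balls have uniformly bounded finite cardinality, and such that the Rips complex $P_r=P_r(X)$ is connected for large $r$. Call $X$ *standard* if it is of one of three types.

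- **(H)** A group as in Theorem A(1), with a word metric.
- **(C)** A group as in Theorem A(2), with a word metric.
- **(A)** A quasi-geodesic space of finite asymptotic dimension, with transitive isometry group, which is coarsely uniformly acyclic over ℤ and whose coarse cohomology is a single copy of ℤ in one degree.

The last two notions are those of [M, §2]. Groups as in Theorem A(3) have type (A).

**Theorem C.** *Let X be a space coarsely equivalent to a standard space. Let a profinite group U act isometrically on X with open stabilisers. Then some open subgroup $U_0$ satisfies*
$$\sup\{d(y,gy): y\in X,\ g\in U_0\}<\infty .$$

### Method and credit

The starting point is the idea of [M]. For a commensurated subgroup, one replaces the missing quotient group by the coset space, computes its coarse cohomology, and reads algebraic structure from it. There the cohomology is concentrated in degree one and produces a splitting. Here it is that of $\mathbb R^n$. We turn it into a signature class, which forces the commensurated subgroup to be almost normal in the strong sense of Theorem B. In Theorem A the commensurated subgroup is a profinite one.

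Using signatures and characters against profinite actions is an idea of [O], although no result of that preprint is used. The suspension trick in §4 follows Dranishnikov [D]. The parity statement in §5 is a large-scale analogue of Quinn's local index [Q]. The construction in §6 is a form of Atiyah's cyclic power operation.

## 2. Poincaré spaces and their signatures

Let Λ be ℤ or ℂ. A *module* over $X$ is a set $S$ with a map $\pi:S\to X$ whose fibres have uniformly bounded size. Morphisms are Λ-matrices with bounded entries and finite propagation. They are bounded operators on $\ell^2$, and conjugate transposition gives a duality. A *complex* is a bounded chain complex in the idempotent completion of this category.

Let $C(r)$ be the simplicial chain complex of $P_r$, with each simplex placed at one of its vertices. Write $i$ for all the inclusions between these complexes. We have:

**(1)** For every complex $A$, augmentation gives a quasi-isomorphism from $\varinjlim_r\operatorname{Hom}(A,C(r))$ to the complex of bounded cochains on $A$.

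For a single module $S$, this follows by coning the image of each $s\in S$ to $\pi(s)$. The general case follows by taking summands and filtering by degree.

A *model* of $X$ is a complex $D$ with chain maps $a:D\to C(r_0)$ and $b_r:C(r)\to D$, for $r\ge r_0$, such that
$$b_si\simeq b_r,\qquad b_{r_0}a\simeq1,\qquad iab_r\simeq i\ \text{ in } C(s)\text{ for } s\gg r .$$
Thus $D$ is isomorphic to the direct system $(C(r))$ up to homotopy. Models are unique up to homotopy equivalence, and (1) computes $\operatorname{Hom}(A,D)$.

We call $X$ *Poincaré of dimension n* if it has an integral model with $D^{n-*}\simeq D$. This is a coarse invariant.

The finitely supported homology of $D$ is that of a point. Hence, for a Poincaré space and any abelian group $E$:

**(2)** The inverse system $(H^k_c(P_r;E))_r$ is pro-isomorphic to $E$ for $k=n$, and to $0$ otherwise.

We write $\omega\in H^n_c(P_r;\mathbb Z)$ for the resulting compatible classes.

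**Lemma 2.1.** *Suppose there are chain maps $e_r:C(r)\to C(r_0)$ with $e_si\simeq e_r$, and with $ie_r\simeq i$ in $C(s)$ for $s\gg r$. Then X has a model.*

*Proof.* The map $e=e_{r_0}$ satisfies $e^2\simeq e_sie\simeq e_si\simeq e$. The bounded homotopy category of an idempotent complete additive category is idempotent complete [BS]. So $e\simeq ab$ with $ba\simeq1$. Put $b_r=be_r$. ∎

**Lemma 2.2.** *Standard spaces are Poincaré.*

*Proof.* For a PD group, pass to the orientation subgroup and take a finite projective resolution of ℤ. It is self-dual. It is a model because the $C(r)$ are finite free complexes whose union is a resolution.

Now let $X$ have type (A), with asymptotic dimension $d$ and cohomology in degree $n$. Say that a chain has *size at most N at x* if it is supported over $B(x,N)$ and its coefficients are at most $N$ in absolute value.

For each $k,t$ there is $t'$ such that reduced $k$-cycles of $C(t)$ bound in $C(t')$. Up to isometry there are only finitely many cycles of a given size. So the size of a filling can be bounded in terms of the size of the cycle.

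*A model.* Given $r$, partition $X$ into uniformly bounded sets so that every $r$-ball meets at most $d+1$ of them. Collapsing each set to one of its points maps $P_r$ into the $d$-skeleton of some $P_s$. Filling simplices one dimension at a time maps the chains of this skeleton into $C(t)$, where $t$ is independent of $r$. We obtain augmentation-preserving maps $e'_r:C(r)\to C(t)$.

Since $C(t)$ is finite-dimensional, there is $r_0$ such that any two augmentation-preserving maps $C(t)\to C(t)$ become homotopic in $C(r_0)$. The same then holds for two such maps $C(r)\to C(t)$. Indeed, by (1) they are homotopic in some $C(s)$, and we may compose with $e'_s$. Hence Lemma 2.1 applies to $e_r=ie'_r$.

*Duality.* Put $Q=D^{n-*}$. The finitely supported cochains of $D$ compute coarse cohomology, so the finitely supported homology of $Q$ is ℤ in degree $0$. We claim that, uniformly in $x$:

- the generator has a representative of bounded size at $x$;
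- cycles of bounded size at $x$ have bounded homology class;
- those which are boundaries have fillings of bounded size at $x$.

At a single point this holds by finiteness. For an isometry $g$, put $g_\#=b_{r_0}ga$. The identities defining a model make $g_\#$ and $(g^{-1})_\#$ homotopy inverse, with bounds independent of $g$. Their duals transport the three statements to every point.

It follows that $\operatorname{Hom}(S,Q)$ has homology $\ell^\infty(S;\mathbb Z)$, concentrated in degree $0$. Successive fillings also give a chain map $\theta:C(r_0)\to Q$ sending each vertex to a representative of the generator. By (1), the cone $A$ of $\theta a$ has $\operatorname{Hom}(S,A)$ acyclic for every $S$. So $\operatorname{Hom}(A,A)$ is acyclic and $A$ is contractible. ∎

### The signature

Let $X$ be Poincaré of dimension $n$. By (1), $\operatorname{Hom}(D,D)$ has homology Λ in degree $0$ and none in positive degrees. Therefore $D\otimes D:=\operatorname{Hom}(D^{-*},D)$ has homology Λ in degree $n$, generated by the duality equivalence, and none above degree $n$.

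Also by (1), augmenting either factor identifies the homology of $D\otimes D$ with that of the bounded chains of $D$. The Alexander–Whitney diagonal inverts both identifications. So transposition acts trivially on homology.

The duality therefore extends to a symmetric Poincaré structure φ in the sense of Ranicki [R1], unique up to equivalence. Over ℤ it is determined up to sign.

Suppose $4\mid n$. A Poincaré complex over a unital C\*-algebra has a Mishchenko signature in $K_0$, which is natural, additive, and invariant under homotopy equivalence and cobordism [HR]. Apply this to the norm closure of $\operatorname{End}(S)$, where $S$ contains all the terms of $D\otimes\mathbb C$ as summands. We get a class
$$\sigma(X)\in K_0(C^*X)$$
in the K-theory of the Roe algebra.

**Lemma 2.3.** *Let a profinite group U act isometrically on X with open stabilisers. After passing to an open subgroup of U, we have $\sigma(X)=[p_0]-[p_1]$, where:*

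- *$S\to X$ is an equivariant module with open stabilisers;*
- *$p_0,p_1$ are U-invariant projections in the norm closure of $\operatorname{End}(S)$.*

*Proof.* Work over ℂ. The $C(r)$ are equivariant complexes, being the antisymmetric summands of modules of ordered simplices. Entrywise averaging,
$$\operatorname{Av}(T)=\int_U uTu^{-1}\,du,$$
preserves bounds on entries and on propagation.

Averaging the homotopies shows that $e_r=\operatorname{Av}(ab_r)$ satisfies the hypotheses of Lemma 2.1 equivariantly. So there is an equivariant model $D'$. Forgetting the action, $D'\simeq D\otimes\mathbb C$. Transport φ to $D'$.

The homotopy class of a map $\theta:D'^{\,n-*}\to D'$ is detected by one number: the augmentation of $\theta(w)$, where $w$ is a finitely supported cocycle representing ω. Shrink $U$ so that it fixes $w$. Averaging then leaves this number unchanged.

Thus $\operatorname{Av}(\varphi)$ is an equivariant symmetric structure equivalent to φ. Averaging a contraction of the cone of its duality map shows that it is equivariantly Poincaré. Take its signature over the closure of the algebra of equivariant endomorphisms. ∎

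## 3. Pairing with slowly varying projections

A map $q$ from $X\times Z$ to a metric space is *(ε,r)-slow* if $d(q(x,z),q(x',z))\le\varepsilon$ whenever $d(x,x')\le r$. Throughout, ε is small.

Let $Z$ be locally compact and second countable, and let Σ be a finite-dimensional Hilbert space. A *family* is a continuous map $q$ from $X\times Z$ to the projections on Σ, equal to a constant $q_\infty$ outside a compact set. Write $q_z$ for multiplication by $q(\cdot,z)$.

Suppose $q$ is (ε,r)-slow and $T$ has propagation at most $r$. The Schur test gives
$$\|[T\otimes1,q_z]\|\le\varepsilon\,\|T\|\,\sup_x|B(x,r)|. \tag{3}$$
This bound does not depend on Σ.

Let $p\in C^*X$ be a projection, and write $p$ also for $p\otimes1$. If $\|[p,q_z]\|<1/4$ for all $z$, then $1/2$ is not in the spectrum of $pq_zp$. The projections $1_{[1/2,1]}(pq_zp)$ differ from $p\otimes q_\infty$ by a compactly supported family of compact operators. Their difference class is denoted
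$$\langle p,q\rangle\in K^0(Z).$$
If all the data are equivariant for a compact group Π acting trivially on $Z$, the class lies in $K^0_\Pi(Z)$.

Affine interpolation followed by functional calculus extends $q$ to a projection $\bar q$ over $P_r\times Z$. We write $[\bar q]\in K^0(P_r\times Z)$ for its difference with $q_\infty$. Let $\mu:K_0(P_r)\to K_0(C^*X)$ be the coarse assembly map on locally finite K-homology.

**Lemma 3.1.** *Suppose $\mu(\xi)=\nu([p_0]-[p_1])$, with $\xi\in K_0(P_{r_0})$ and $\nu\in\mathbb Z$. There are $\varepsilon>0$ and $r\ge r_0$ such that, for all Z and Σ and every (ε,r)-slow family q, the pairings are defined and*
$$\nu\big(\langle p_0,q\rangle-\langle p_1,q\rangle\big)=\xi/[\bar q]\ \in K^0(Z),$$
*where the right side is the slant product.*

*Proof.* It suffices to prove the assertion for all large $j$, given any sequence of $(1/j,j)$-slow families $q_j$ with parameter spaces $Z_j$.

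By (3), the maps $T\mapsto(Tq_j)_j$ and $T\mapsto(T\otimes q_{j,\infty})_j$ are \*-homomorphisms on $C^*X$ modulo null sequences. They agree modulo $\prod_j C_0(Z_j,\mathcal K)$. This pair induces a homomorphism
$$K_0(C^*X)\to\prod_jK^0(Z_j)\Big/\bigoplus_jK^0(Z_j),$$
which sends $[p]$ to $(\langle p,q_j\rangle)_j$.

Identify $K_0(P_{r_0})$ with the K-theory of the localisation algebra. This algebra is generated by bounded uniformly continuous paths $(T_t)_{t\ge1}$ whose propagation tends to zero. The identification is implemented by the asymptotic morphism $T\otimes f\mapsto T_tf$, and μ is evaluation at $t=1$ [QR, WY].

Each such path asymptotically commutes with $\bar q_j$ as $j\to\infty$, uniformly in $t$. So, for large $j$, the pairing of a representative of ξ with $\bar q_j$ is defined for all $t$ and is independent of $t$. At $t=1$ it is the pairing of $\mu(\xi)$ with $q_j$. As $t\to\infty$ it is the slant product. ∎

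We also need a Bott projection with a dimension-free Lipschitz bound. Let $W$ be a finite-dimensional Hermitian space and $\Sigma=\bigwedge^*W$. Let γ be the grading and $c(w)$ the self-adjoint Clifford multiplication. Put
$$\beta_W(w)=\tfrac12\Big(1+\gamma\cos\theta+\frac{c(w)}{|w|}\sin\theta\Big),\qquad\theta=\min(2\pi|w|,\pi).$$
This projection is π-Lipschitz, unitarily equivariant, and constant for $|w|\ge1/2$. It represents the equivariant Bott class.

If a cyclic group $\langle g\rangle$ acts unitarily on $W$, the restriction of this class to $W^g$ is the Bott class of $W^g$ times $\sum_i(-1)^i\bigwedge^i(W^g)^\perp$. The character of the latter factor at $g$ is
$$\det\big(1-g\mid (W^g)^\perp\big)\ne0. \tag{4}$$

## 4. Moving a map of degree one

Let $\mathbb S^k$ be the unit sphere, with base point $z_0$. Let $X$ be Poincaré of dimension $n$.

An *(ε,r)-probe* is a continuous (ε,r)-slow map
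$$G:X\times\mathbb R^N\to\mathbb S^{n+N}$$
which equals $z_0$ outside a compact set and has degree ±1. The degree condition means that its extension to $P_r\times\mathbb R^N$, by affine interpolation and radial projection, pulls the fundamental class back to $\pm\omega\times[\mathbb R^N]$. The *footprint* of $G$ is the set of $x$ with $G(x,\cdot)\not\equiv z_0$.

Call $X$ *mobile* if for all $\varepsilon,r$ there is $R$ with the following property. For all $x_0,y\in X$ there is a compactly supported homotopy of (ε,r)-probes $G_t$ such that the footprint of $G_0$ lies in $B(x_0,R)$ and that of $G_1$ lies in $B(y,R)$. The number $N$ may depend on all the data. Pulling back probes shows that mobility is a coarse invariant.

**Proposition 4.1.** *Standard spaces of dimension $n\ge2$ are mobile. For types (A) and (C), one value of N works for all data.*

*Proof.* We first show that for each large $s$ there are maps $f_y:P_s\to\mathbb S^n$, $y\in X$, with these properties:

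- each pulls the fundamental class back to ω;
- they are translates of one compactly supported map, up to a reflection of the sphere, and $f_y$ is supported uniformly near $y$;
- any two are homotopic with compact support.

The class ω is realised by a compactly supported map on the $(n+1)$-skeleton of any $P_t$. The obstructions to extending it lie in $H_c^{k+1}(P_t;\pi_k\mathbb S^n)$ with $k>n$. The obstructions to a homotopy between two maps realising ω lie in $H^k_c(P_t;\pi_k\mathbb S^n)$ with $k>n$.

By (2), each obstruction dies on restriction from a sufficiently large Rips complex to a prescribed one. Each Rips complex is finite-dimensional. So there is $s'$ such that any two maps on $P_{s'}$ realising ω become homotopic on $P_s$. Starting still further out produces such a map on $P_{s'}$. Isometries preserve $\pm\omega$, so its translates give the $f_y$.

In what follows, $f_t$ is a compactly supported homotopy from $f_{x_0}$ to $f_y$.

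Let $\rho:\mathbb R^k\to\mathbb S^k$ wrap the unit ball radially over the sphere and send $|w|\ge1$ to $z_0$. Define $w\wedge\rho(u)=\rho(w,u)$. This is a continuous map $\mathbb R^N\times\mathbb S^n\to\mathbb S^{N+n}$ of degree ±1. It is π-Lipschitz in $w$, independently of $N$.

*Type (H).* Let $\phi$ be a coarse embedding in Hilbert space. Take λ large. Choose $s$ so that $|\phi(x)-\phi(x')|\le4\lambda$ implies $d(x,x')\le s$.

Let $F\subset X$ be a finite set containing the $(s+2r)$-neighbourhood of all simplices that meet the support of the homotopy. Let $\mathbb R^N$ be the span of $\phi(F)$. Where possible, define $\psi(v)\in P_s$ by the normalised weights $(2\lambda-|v-\phi(x)|)_+$, $x\in F$. Put
$$G_t(x,v)=\frac{v-\phi(x)}{\lambda}\wedge f_t(\psi(v))$$
when $x\in F$ and $|v-\phi(x)|\le\lambda$, and $G_t(x,v)=z_0$ otherwise.

If $G_t(x,v)\ne z_0$, then $x$ is a vertex of a simplex meeting the support of $f_t$. This bounds the two end footprints, and shows that $B(x,r)\subset F$. The second factor does not depend on $x$, so $G_t$ is (ε,r)-slow for large λ.

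*Type (A).* Cover $X$ by uniformly bounded families $\mathcal V_0,\dots,\mathcal V_d$, with distinct members of each family more than $3\lambda$ apart. Choose a point in every member. Define $\phi:X\to\mathbb R^{d+1}$ by
$$\phi_i(x)=\big(1-d(x,\textstyle\bigcup\mathcal V_i)/\lambda\big)_+ .$$
If $\phi_i(x)>0$, let $c_i(x)$ be the chosen point of the unique member of $\mathcal V_i$ within λ of $x$.

For $|v-\phi(x)|<1/2$, define $\psi(x,v)\in P_s$, with $s$ large, by placing the normalised weights $(v_i-\frac12)_+$ on the points $c_i(x)$. Put
$$G_t(x,v)=4(v-\phi(x))\wedge f_t(\psi(x,v)),$$
extended by $z_0$. If $d(x,x')\le r\le\lambda$, then $\psi(x,v)=\psi(x',v)$ whenever both are defined. Hence $G_t$ is slow for large λ. The end footprints are bounded because $\psi(x,v)$ is uniformly near $x$.

*The degree in these two cases.* Extend $\phi$ affinely over the relevant simplices of $P_r$. The same formula gives a map close to the interpolated probe, and hence homotopic to it. On its support, the point $u\in P_r$ and the point ψ lie in a common simplex of $P_s$. Deform ψ linearly to $u$, and then deform $\phi$ to $0$. The result is a suspension of $f_t$, which has degree ±1.

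*Type (C).* Let $\kappa:X\to Y$ be a quasi-isometry to a proper CAT(0) space. For large $s$, a partition of unity gives a proper Lipschitz map $\psi:Y\to P_s$ coarsely inverse to κ. Let $c_{o,\delta}$ be the geodesic contraction towards $o\in Y$ by the factor δ. It is proper and δ-Lipschitz. Consider
$$f_y\circ\psi\circ c_{\kappa(y),\delta}\circ\kappa:X\to\mathbb S^n .$$
The $f_y$ are equicontinuous, so one value of δ makes all these maps slow. Their footprints have uniformly bounded radius. Extending κ over $P_r$ and increasing δ to $1$ shows that their degree is ±1.

To pass from $x_0$ to $y$, first decrease δ enough for the whole homotopy $f_t$. Then move the centre along a geodesic, apply the homotopy $f_t$, and restore δ. Here $N=0$. ∎

We shall use probes in vector-valued form. For any $l\ge N+1$, write a point of $\mathbb R^l$ as $(v,\tau,w)\in\mathbb R^N\times\mathbb R\times\mathbb R^{l-N-1}$. Let $\bar\tau$ be the point of $[0,1]$ nearest to τ, and put
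$$\ell(x,v,\tau,w)=\big(z_0+\bar\tau\,(G(x,v)-z_0),\ w\big)\in\mathbb R^{n+l}. \tag{5}$$
This map has four properties.

- It is (ε,r)-slow.
- It satisfies $|\ell|\ge1$ outside a compact set.
- For $x$ outside the footprint, $|\ell(x,\cdot)|\ge1$ and $\ell(x,\cdot)$ is independent of $x$.
- It has degree ±1 over the origin, because the open chords from $z_0$ parametrise the open unit ball.

## 5. The signature has a nonzero top component

For a Poincaré space of dimension divisible by $4$, consider the following coarse invariant condition.

**(∗)** There are $r$, an integer $\nu\ne0$ and $\xi\in K_0(P_r)$ such that $\mu(\xi)=\nu\sigma(X)$ and $\langle\operatorname{ch}\xi,\omega\rangle\ne0$.

Each type of standard space is preserved by taking products with ℤ. For type (A) this uses the Künneth theorem [M, Theorem 4.5].

**Proposition 5.1.** *If X is standard, then some $X\times\mathbb Z^l$ has positive dimension divisible by 4 and satisfies (∗).*

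### Proof for type (H)

Pass to the orientation cover and multiply by a torus. We obtain a closed oriented aspherical manifold $M$ of dimension $n\ge8$ with $4\mid n$.

Smooth and topological oriented bordism agree rationally [KS]. So, for some $\nu>0$, the union of ν copies of $M$ is bordant over $M$ to a smooth manifold $M'$. By surgery we may assume that $M'$ is connected and $\pi_1M'=\pi_1M$.

The Mishchenko signature is a bordism invariant, and for a smooth manifold it is the index of the signature operator [HR]. Thus $\nu\sigma(X)=\mu(\xi)$, where ξ is the image of the signature operator of $\widetilde{M'}$. The top component of the Chern character of that operator is $\pm2^{n/2}[\widetilde{M'}]$. Hence $\langle\operatorname{ch}\xi,\omega\rangle=\pm2^{n/2}\nu$. ∎

### Proof for types (A) and (C)

Multiply by $\mathbb Z^2$ so that Proposition 4.1 applies. Since $N$ is fixed, we can fix $l\ge N+1$ with $4\mid n+l$.

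Take the maps (5) for slower and slower probes, and restrict them to finer and finer lattices in $\mathbb R^l$. Multiply them by $\sqrt{n+l}$ and truncate each coordinate to $[-1,1]$. Rename $X\times\mathbb Z^l$ as $X$, and its dimension as $n$. We obtain $(1/j,j)$-slow maps
$$F_j:X\to[-1,1]^n\subset\mathbb C^{n/2}$$
of degree ±1, each sending all but finitely many points to the boundary. We shall prove that
$$\langle\sigma(X),\beta\circ F_j\rangle\ne0\quad\text{for all large }j. \tag{6}$$

This suffices. Coarse assembly is an isomorphism for spaces of finite asymptotic dimension [Y] and for proper CAT(0) spaces [FO]. So $\sigma(X)=\mu(\xi)$ for some $\xi\in K_0(P_r)$. By Lemma 3.1, the number in (6) is $\pm\langle\operatorname{ch}\xi,\omega\rangle$.

**Step 1: a local index.** Put
$$Y^k_j=\partial\big([-j,j]^k\times[0,\infty)\big)\subset\mathbb R^{k+1},$$
with the ambient $\ell^1$ metric and the unit cubical structure. It is homeomorphic to $\mathbb R^k$.

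Define an additive category with involution $\mathcal C^k(\Lambda)$ as follows. Its objects are sequences of locally finite based modules over the $Y^k_j$. Its morphisms are sequences of matrices of uniformly bounded propagation, identified when they agree for large $j$. Let $\mathcal C^k_b\subset\mathcal C^k(\mathbb C)$ be the subcategory in which operator norms are also uniformly bounded.

Write $L_*$ for quadratic L-theory with decoration $-\infty$. We use the following facts [CP, R2].

- Karoubi filtrations give natural long exact sequences.
- An Eilenberg swindle compatible with the involution makes $L_*$ vanish.
- Idempotent completion does not change $L_*$, and changing the decoration does not change $L_*[\frac12]$.

Over ℂ we identify quadratic and symmetric L-theory by symmetrisation.

Cut $Y^k_j$ along $\{y_k=0\}=Y^{k-1}_j$. Objects supported near a half, or near the cut, give Karoubi filtrations. For large $j$, a point within a fixed distance of both halves is within that distance of the cut. So there is a Mayer–Vietoris sequence.

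On the half $y_k\ge0$, consider the maps
$$T^m(y',y_k,t)=\big(y',\ \min(y_k+m,j),\ t+(y_k+m-j)_+\big),\qquad m\ge0 .$$
They are the iterates of a map moving points by distance $1$. They are 1-Lipschitz and increase $y_k+t$ by $m$. Thus $\bigoplus_mT^m_*$ is a swindle preserving propagation, norms and local finiteness. The other half is symmetric.

For each of the three kinds of category, the boundary map is therefore an isomorphism $L_k(\mathcal C^k)\cong L_{k-1}(\mathcal C^{k-1})$. Write $C(Y^k)$ for the sequence of cellular chain complexes. For a sequence of forms $V$, the boundary map takes $V\otimes C(Y^k)$ to $\pm V\otimes C(Y^{k-1})$.

Iterating, and then taking signatures term by term, defines
$$\operatorname{loc}:L_n(\mathcal C^n)\to\mathbf Z:=\prod_j\mathbb Z\Big/\bigoplus_j\mathbb Z .$$
We normalise it by $\operatorname{loc}C(Y^n)=1$. It is compatible with the functors $\mathcal C^n_b\to\mathcal C^n(\mathbb C)\leftarrow\mathcal C^n(\mathbb Z)$. On $L_n(\mathcal C^n(\mathbb Z))$ it takes values in $8\mathbf Z$, since even unimodular forms have signature divisible by $8$.

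**Step 2: comparison with the analytic pairing.** The signature of a Poincaré complex over $\mathcal C^n_b$ is a difference of sequences of projections. These asymptotically commute with $\beta(y/j)$, by the estimate (3) applied to the unit cubes. Pairing as in §3 gives an additive cobordism invariant $\operatorname{Ind}$ with values in $\mathbf Z$.

Put $c=\operatorname{Ind}C(Y^n)$. We claim that
$$\operatorname{Ind}(\alpha)=c\cdot\operatorname{loc}(\alpha). \tag{7}$$
This is clear for $\alpha=V\otimes C(Y^n)$, where $V$ is a sequence of diagonal forms with entries ±1. Every nonsingular form over $\mathcal C^0_b$ is isomorphic to such a $V$. By Step 1, these classes generate after inverting $2$. Since $\mathbf Z$ is torsion-free, (7) follows.

Define proper maps $h_j:X\to Y^n_j$ by
$$h_j(x)=\big(jF_j(x),\ d(x,F_j^{-1}((-1,1)^n))\big).$$
They take bounded propagation to uniformly bounded propagation. For $\alpha=h_*(D,\varphi)$, the sequence $\operatorname{Ind}(\alpha)$ is the sequence in (6).

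Apply this first to $\mathbb Z^n$, with $F_j$ the truncation of $x/j^2$. By the case (H) and Lemma 3.1, the left side of (7) is eventually nonzero. Hence $c_j\ne0$ for large $j$. It remains to prove that $\operatorname{loc}h_*(D,\varphi)$ is eventually nonzero for our space $X$.

**Step 3: the local index is ±1 modulo 8.** Work in $\mathcal C^n(\mathbb Z)$, where no norm bounds are required. At any fixed scale, the $Y^n_j$ are uniformly contractible for large $j$. So there is an augmentation-preserving chain map $h:h_*D\to C(Y^n)$.

Since $F_j$ has degree ±1, we can orient each $Y^n_j$ so that $h$ preserves fundamental classes. As in §2, a symmetric structure on $C(Y^n)$ is determined by its fundamental class in locally finite homology. So $h$ is a degree-one map of symmetric Poincaré complexes. The usual Umkehr splitting [R1] gives
$$h_*(D,\varphi)\simeq C(Y^n)\oplus(K,\varphi_K).$$

For a module $S=(S_j)$, put $\widehat S=\prod_j\mathbb F_2^{S_j}/\bigoplus_j\mathbb F_2^{S_j}$. Applied to complexes, this additive functor computes locally finite homology modulo $2$. For both $X$ and $Y^n_j$, that homology is $\mathbb F_2$ in degree $n$, and $h$ is an isomorphism on it. Thus $\widehat K$ is acyclic.

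The obstruction to a quadratic refinement of $\varphi_K$ lies in the hyperquadratic group $\widehat Q^n(K)$, by the exact sequence $Q_n\to Q^n\to\widehat Q^n$ [R1]. The groups $\widehat Q^*$ are the Tate cohomology of transposition on $K\otimes K$. They form a homology theory on bounded complexes [W].

For a single module $S$, the off-diagonal matrices form an induced $\mathbb Z/2$-module. Hence $\widehat Q^*(S)$ is $\widehat S$ in even degrees and $0$ in odd degrees. This identification is natural, because for symmetric $B$,
$$(ABA^t)_{xx}\equiv\sum_yA_{xy}B_{yy}\pmod2 .$$
Filtering $K$ by degree gives a spectral sequence converging to $\widehat Q^*(K)$. Its second page consists of copies of $H_*(\widehat K)=0$.

So $\varphi_K$ is the symmetrisation of an integral quadratic structure, and $\operatorname{loc}K\in8\mathbf Z$. Therefore the terms of $\operatorname{loc}h_*(D,\varphi)$ are eventually congruent to ±1 modulo $8$. With (7), this proves (6). ∎

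## 6. Proof of Theorem C

We may replace $X$ by $X\times\mathbb Z^l$, with $U$ acting trivially on the second factor. By Propositions 4.1 and 5.1, we may then assume that $X$ is Poincaré of dimension $n$ divisible by $4$, is mobile, and satisfies (∗).

Make the following choices, in order.

1. Shrink $U$ and choose $S,p_0,p_1$ by Lemma 2.3.
2. Choose $(\varepsilon,r)$ by Lemma 3.1.
3. Let $R$ be the mobility constant for $(\varepsilon/\pi,r)$.
4. Fix $x_0\in X$. Let $U_0$ be the open subgroup fixing $B(x_0,R)$ and its preimage in $S$ pointwise.

We show that $d(y,gy)\le2R$ for all $g\in U_0$ and $y\in X$. Suppose this fails for some $g$ and $y$. Let Π be the closure of $\langle g\rangle$.

Choose a homotopy of probes from $x_0$ to $y$. Convert it by (5), with $l$ even, into maps
$$\ell_t:X\times\mathbb R^l\to\mathbb R^{n+l}=\mathbb C^k .$$
Let $F$ be a finite Π-invariant set containing $y$ and all the footprints. Let $m\ge2$ be the order of $g$ on $F$. Then Π acts on $W=(\mathbb C^k)^m$ through $\mathbb Z/m$, by cyclic shifts. Define
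$$\Phi_t(x,z)=\frac1{\sqrt m}\big(\ell_t(g^{-i}x,z)\big)_{i=0}^{m-1}\in W,\qquad q_t=\beta_W\circ\Phi_t .$$

The map $\Phi_t$ is Π-equivariant. Over $F$ this is clear. Outside $F$, its value is diagonal and independent of $x$. Also $|\Phi_t|\ge1$ outside a compact set.

If $d(x,x')\le r$, then
$$|\Phi_t(x,z)-\Phi_t(x',z)|^2=\frac1m\sum_i|\ell_t(g^{-i}x,z)-\ell_t(g^{-i}x',z)|^2\le(\varepsilon/\pi)^2 .$$
So $q_t$ is an (ε,r)-slow equivariant family, however large $m$ is. By homotopy invariance,
$$I=\langle p_0,q_t\rangle-\langle p_1,q_t\rangle\in K^0_\Pi(\mathbb R^l)=R(\Pi)$$
is independent of $t$. We compute it at both ends.

**At t = 1.** The footprint lies in $B(y,R)$, which is disjoint from its $g$-translate. For any $x$, no two cyclically consecutive points $g^{-i}x$ both lie in the footprint. So at least half of the vectors $\ell_1(g^{-i}x,z)$ have norm at least $1$, and $|\Phi_1|^2\ge1/2$ everywhere. Thus $q_1$ is constant and $I=0$.

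**At t = 0.** The footprint is fixed pointwise by Π. Therefore $\Phi_0$ is $\ell_0$ followed by the diagonal isometry $\mathbb C^k\cong W^g$. In particular, $q_0$ splits as $\bigoplus_\chi q_\chi$ according to the characters χ of Π on $\bigwedge^*W$.

The points of $S$ over the footprint are also fixed. So $q_0-q_\infty$ is supported on $(\ell^2S)^\Pi\otimes\bigwedge^*W$. The projections $p_i$ preserve this subspace and its orthogonal complement, and the complement contributes nothing to the pairing. Hence
$$I=\sum_\chi\big(\langle p_0,q_\chi\rangle-\langle p_1,q_\chi\rangle\big)\,\chi ,$$
where the coefficients are non-equivariant pairings.

Apply Lemma 3.1 to each $q_\chi$. Using (4) and the fact that $\ell_0$ has degree ±1, we get
$$\nu\operatorname{tr}(g\mid I)=\sum_\chi\chi(g)\ \xi/[\bar q_\chi]=\pm\det\big(1-g\mid(W^g)^\perp\big)\,\langle\operatorname{ch}\xi,\omega\rangle\ne0 .$$
This contradicts $I=0$. ∎

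## 7. Proofs of Theorems A and B

We use the theorem of Schlichting and Bergman–Lenstra [BL]: if the indices $[H:H\cap gHg^{-1}]$ are uniformly bounded over $g\in G$, then $H$ is commensurable with a normal subgroup of $G$.

### Proof of Theorem B

Give $B=\Gamma/H$ the Hausdorff metric on cosets. By [M, Propositions 4.2 and 4.4], $B$ is quasi-geodesic, has bounded geometry, and is coarsely uniformly acyclic. The group Γ acts transitively on it.

The split Künneth sequence [M, Theorem 4.5] says that $H^*(\Gamma;\mathbb Z\Gamma)$ is the cohomology of
$$H^*(H;\mathbb ZH)\otimes^{\mathbf L}_{\mathbb Z}H^*_{\rm coarse}(B;\mathbb Z).$$
Since Γ is a virtual PD group, this is a single copy of ℤ. So both factors are invertible in the derived category of ℤ, and hence are shifts of ℤ. Therefore $B$ is standard of type (A).

The stabiliser of the base coset in $\operatorname{Isom}(B)$ is profinite. By Theorem C, a finite-index subgroup of $H$ has uniformly bounded displacement on $B$. So the $H$-orbits in $B$ have uniformly bounded cardinality. These cardinalities are the indices $[H:H\cap\gamma H\gamma^{-1}]$, and [BL] gives the first assertion.

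For the last assertion we follow Mosher [Mo]. Let $H$ be non-elementary hyperbolic. Conjugation by $\gamma\in\Gamma$ induces a quasi-isometry $c_\gamma$ of $H$, so Γ acts on $\partial H$. Let $b$ be a coarse barycentre map from triples of distinct boundary points to $H$. Fix a triple η and put
$$s(\gamma)=\gamma\,b(\gamma^{-1}\eta)\in\gamma H .$$
For $h\in H$, the distance $d(s(\gamma h),s(\gamma))$ is uniformly bounded. So is $d(s(\gamma a),s(\gamma))$ for each generator $a$ of Γ. Indeed, $ax$ is uniformly close to $c_a(x)$ for $x\in H$, and $c_a$ coarsely preserves barycentres.

Thus $s$ gives a coarsely Lipschitz section of $\Gamma\to B$. Such a section is a quasi-isometric embedding, so $\operatorname{asdim}B\le\operatorname{asdim}\Gamma$. ∎

### Proof of Theorem A

Let $G$ be a compactly generated locally compact group quasi-isometric to any standard space. We use the Gleason–Yamabe theorem in the following form: an almost connected locally compact group has a largest compact normal subgroup, and the quotient by it is a Lie group.

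Divide $G$ by the largest compact normal subgroup of $G^\circ$. Then $G^\circ$ is a Lie group with no nontrivial compact normal subgroup.

By van Dantzig's theorem, $G$ has an open almost connected subgroup. Let $U$ be the largest compact normal subgroup of that subgroup. Then $U\cap G^\circ=1$, so $U$ is profinite and centralises $G^\circ$. The subgroup $O=G^\circ U\cong G^\circ\times U$ is open.

Give $G/U$ the $G$-invariant word metric coming from a compact $U$-bi-invariant generating neighbourhood. It is quasi-isometric to $G$. We construct a $U$-invariant net in it.

Suppose $u\in U$ preserves a coset $tO$, and write $t^{-1}ut=zu'$ with $z\in G^\circ$ and $u'\in U$. The centraliser of $G^\circ$ is normal in $G$, so $z$ is central in $G^\circ$. It also lies in a compact subgroup, so $z=1$. Thus $u$ fixes $tO/U$ pointwise.

Choose a maximal 1-separated set $\Delta\subset G^\circ$ for a left-invariant Riemannian metric. Choose representatives $t$ of the double cosets $U\backslash G/O$, and put
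$$X=\{ut\delta U: u\in U,\ \delta\in\Delta,\ t\text{ a representative}\}.$$
By the preceding paragraph, $X$ meets each component of $G/U$ in a single translate of Δ, and $U$ acts on $X$ with open stabilisers.

The set $X$ is coarsely dense. It has bounded geometry, because each translate of a small fixed neighbourhood of the base point contains at most one point of $X$.

Theorem C now gives an open subgroup $U_0\le U$ with uniformly bounded displacement on $G/U$. Equivalently, all conjugates of $U_0$ lie in one compact set.

The image $V$ of $U_0$ in $G/G^\circ$ is compact and open, and all its conjugates lie in a fixed finite union of cosets of $V$. By [BL], $V$ is commensurable with a normal subgroup. The closure of that subgroup is compact, open and normal.

Its preimage $G_1\le G$ is open, normal and almost connected. The largest compact normal subgroup $K$ of $G_1$ is normal in $G$. The open subgroup $G_1/K$ of $G/K$ is Lie, so $G/K$ is Lie.

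Finally, suppose a group quasi-isometric to Γ acts geometrically on a connected locally finite graph. The automorphism group of the graph is totally disconnected, compactly generated and quasi-isometric to Γ. Its Lie quotient is therefore discrete. ∎
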